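\documentclass[leqno,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}
\setlist[enumerate]{label=\normalfont(\roman*)}
\numberwithin{equation}{section}

\begin{document}

\title{Uniformization of fractal spheres by convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a metric $2$-sphere is doubling and linearly locally connected if and only if it is quasisymmetric to the boundary of a convex body in $\R^3$ with Gromov hyperbolic Hilbert metric. Distances on the convex surface are measured to tangent planes. No hypothesis on area, dimension or modulus is needed, so this is a two-dimensional counterpart of the Tukia--V\"ais\"al\"a theorem on quasicircles. For Ahlfors $2$-regular spheres the construction gives an ellipsoid and recovers the Bonk--Kleiner theorem.
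\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Convex uniformization}

In 1980, Tukia and V\"ais\"al\"a \cite{TV} showed that a metric circle is quasisymmetric to the round circle exactly when it is doubling and of bounded turning. For a metric $2$-sphere, the corresponding conditions are the doubling property and linear local connectivity (LLC). Both are necessary for a quasisymmetric parametrization by the round sphere. They are not sufficient, as is shown by spheres containing a piece of Rickman's rug, the product of a line and a snowflake.

Uniformization theorems for surfaces have therefore required further hypotheses. Bonk and Kleiner \cite{BK} assume Ahlfors $2$-regularity or bounds on combinatorial modulus, and Rajala \cite{Raj} assumes reciprocity. Ntalampekos--Romney \cite{NR1,NR2} and Meier--Wenger \cite{MW} assume locally finite area and obtain weakly quasiconformal maps. The proof of Cannon's conjecture announced in \cite{OAI} concerns boundaries of groups. See \cite{Nta} for a survey. Romney \cite{Rom} has recently shown that even a doubling, LLC, Loewner sphere of finite area need not be a quasisphere.

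Here we keep only the two intrinsic conditions and enlarge the class of models. Let $K\subset\R^3$ be a strictly convex body with $C^1$ boundary. For $x,y\in\partial K$ put
\[\delta_K(x,y)=\text{the distance from $y$ to the tangent plane of $K$ at $x$}.\]
For the unit ball, $\delta_K(x,y)=|x-y|^2/2$. We call $K$ \textit{hyperbolic} if $\delta_K$ is a quasimetric. These are the bodies with Gromov hyperbolic Hilbert metric, which were studied by Benoist \cite{Ben1}. Definitions are collected in Section \ref{sec:prelim}.

\begin{thm}\label{thm:main}
Let $X$ be a metric space homeomorphic to the $2$-sphere. The following are equivalent.
\begin{enumerate}
\item $X$ is doubling and linearly locally connected.
\item There are a hyperbolic convex body $K\subset\R^3$ and a quasisymmetric homeomorphism $h\colon X\to(\partial K,\delta_K)$.
\end{enumerate}
The distortion function of $h$ can be chosen to depend only on the constants in {\normalfont(i)}.
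\end{thm}

The original proof of the Bonk--Kleiner theorem rests on Koebe's circle packing theorem. The discrete ancestor of Theorem \ref{thm:main} is instead Steinitz's theorem on convex polyhedra, in its proof by Tutte embeddings and Maxwell--Cremona lifts \cite{RG}.

The general scheme is that of \cite{BK,NR1}. We approximate $X$ by a polyhedral surface, apply classical uniformization, and pass to a limit. Without control of area the conformal maps can degenerate, and two further steps are needed.

The first is to equip the polyhedral surface with a conductivity $\sigma$ such that, for every annulus above the mesh size, the product of its capacities for $\sigma$ and $1/\sigma$ is bounded. We build $\sigma$ from small scales to large ones. At each stage the current is forced through a network of long thin wires, which are tuned so that the constants of the previous stage disappear. Related ideas in homogenization are the approximation of anisotropic media by isotropic ones \cite{MS} and of high-contrast media by networks \cite{BP}. For the quasisymmetric geometry of a given diffusion, see \cite{KM}.

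The second is a distortion theorem for $\sigma$-harmonic coordinates that does not depend on the ellipticity of $\sigma$. These coordinates and their conjugates parametrize the gradient graph of a convex function, and the distortion theorem says that this function reproduces the metric of $X$ up to quasisymmetry. The closest earlier results known to us are those of Caffarelli--Guti\'errez \cite{CG}, who derive a Harnack inequality from the geometry of a given convex function, and of Basok--Chelkak--Laslier--Russkikh \cite{BCLR}, who relate uniform convexity of a Maxwell--Cremona potential to Euclidean crossing estimates. Our potentials are in general far from uniformly convex.

\subsection{Applications}

Every Gromov hyperbolic Hilbert geometry of dimension two is quasi-isometric to the hyperbolic plane \cite{Ben2}. Theorem \ref{thm:main} determines which boundaries occur in dimension three.

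\begin{cor}\label{cor:hilbert}
A metric space is quasisymmetric to the visual boundary of a three-dimensional Gromov hyperbolic Hilbert geometry if and only if it is a doubling LLC $2$-sphere.
\end{cor}

There is also a planar form of the theorem, in terms of the quasidistance used in the theory of the Monge--Amp\`ere equation. For $p\in X$ we equip $X\setminus\{p\}$ with the inverted distance
\[d_p(x,y)=\frac{d(x,y)}{d(x,p)\,d(y,p)}.\]

\begin{thm}\label{thm:plane}
Let $X$ be a doubling LLC $2$-sphere and $p\in X$. There is a strictly convex $C^1$ function $\varphi\colon\R^2\to\R$ such that
\[D_\varphi(\xi,\xi')=\langle\nabla\varphi(\xi)-\nabla\varphi(\xi'),\xi-\xi'\rangle\]
is a quasimetric and $(X\setminus\{p\},d_p)$ is quasisymmetric to $(\R^2,D_\varphi)$.
\end{thm}

Plane sections of $K$ give a purely intrinsic consequence: every such sphere has a system of circles.

\begin{cor}\label{cor:circles}
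Every doubling LLC $2$-sphere contains a family of Jordan curves, uniformly quasisymmetric to the round circle, such that any three distinct points lie on exactly one curve of the family.
\end{cor}

If $X$ is Ahlfors $2$-regular, one can take $\sigma=1$, and then $K$ is an ellipsoid. Thus the construction contains the following known result \cite{BK}.

\begin{cor}[Bonk--Kleiner theorem]\label{cor:BK}
An Ahlfors $2$-regular LLC $2$-sphere is quasisymmetric to the round sphere.
\end{cor}

In general $K$ is not unique, and the construction does not respect symmetries of $X$. In particular, it does not give a proof of Cannon's conjecture.

\subsection{Outline of the paper}
Section \ref{sec:prelim} contains background and the easy direction of Theorem \ref{thm:main}. The conductivities are built in Section \ref{sec:cond}, and the distortion estimates are proved in Section \ref{sec:dist}. Section \ref{sec:unif} completes the proofs of the results above. Section \ref{sec:ex} gives an explicit model for Rickman's rug.

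\section{Preliminaries}\label{sec:prelim}

\subsection{Metric geometry}
Balls are open. A metric space is \textit{doubling} if each ball is covered by boundedly many balls of half the radius. It is \textit{LLC} if, for some $\lambda\ge1$, any two points of a ball $B(x,r)$ lie in a continuum inside $B(x,\lambda r)$, and any two points outside $B(x,\lambda r)$ lie in a continuum outside $B(x,r)$.

A \textit{quasimetric} is a function $q\geq0$ vanishing exactly on the diagonal such that $q(x,y)\le C_0q(y,x)$ and $q(x,z)\le C_0\max\{q(x,y),q(y,z)\}$. Some power of $q$ is comparable to a metric \cite[Proposition 14.5]{Hei}, so the notions above apply to $q$. A homeomorphism $h\colon(X,d)\to(X',q)$ is \textit{quasisymmetric} if
\[\frac{q(h(x),h(y))}{q(h(x),h(z))}\le\eta\left(\frac{d(x,y)}{d(x,z)}\right)\]
for all distinct $x,y,z$ and some homeomorphism $\eta$ of $[0,\infty)$. Such maps preserve the doubling and LLC properties. If $X$ is connected and both spaces are doubling, it suffices, quantitatively, that the left side be bounded when $d(x,y)\le d(x,z)$ \cite[Theorem 10.19]{Hei}.

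The next observation is essentially in \cite[Section 2]{BK}.

\begin{lemm}\label{lem:cross}
If $q$ is a symmetric quasimetric and $q(x,y)q(z,w)\le t\,q(x,z)q(y,w)$, where $t\ge1$, then
\[\min\{q(x,y),q(z,w)\}\le tC_0^2\min\{q(x,z),q(y,w)\}.\]
\end{lemm}
\begin{proof}
Let $n\le n'$ be the two distances on the left and $m\le m'$ those on the right. We may assume $n'>m$. Then $m'\le C_0^2n'$, so $nn'\le tC_0^2mn'$.
\end{proof}

The function $d_p$ is a quasimetric with $C_0=4$. Indeed, if $d(x,z)$ is the least of $d(x,z),d(y,p),d(y,z),d(x,p)$, then $d(x,y)d(z,p)\le4d(y,z)d(x,p)$, and the other cases are symmetric.

\subsection{Convex bodies}
Let $K\subset\R^3$ be strictly convex with $C^1$ boundary and with $0$ in its interior. For $z\in\partial K$ let $f_z$ be the affine function that vanishes on the tangent plane at $z$ and has $f_z(0)=1$. The \textit{Hilbert metric} of the interior is
\[d_K(a,b)=\frac12\log\left(\max_z\frac{f_z(a)}{f_z(b)}\cdot\max_z\frac{f_z(b)}{f_z(a)}\right).\]
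For a general convex body one uses all supporting planes. Both maxima are at least $1$, and segments are geodesics. For $x\in\partial K$ and $0\le s\le1$,
\begin{equation}\label{eq:affine}
f_z((1-s)x)=s+(1-s)f_z(x)\simeq s+\delta_K(z,x).
\end{equation}
The constants depend only on the radii of two balls about $0$, one contained in $K$ and one containing it. Part (i) below is a form of Benoist's criterion \cite{Ben1}.

\begin{prop}\label{prop:body}
Let $K\subset\R^3$ be a convex body.
\begin{enumerate}
\item $K$ is hyperbolic if and only if $d_K$ is Gromov hyperbolic. In this case the Gromov boundary is $\partial K$, and visual metrics are comparable to powers of $\delta_K$.
\item If $K$ is hyperbolic, then $(\partial K,\delta_K)$ is doubling and LLC, with constants depending only on $C_0$ and those in \eqref{eq:affine}.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\delta=\delta_K$, $a=(1-s)x$ and $b=(1-t)y$. If $K$ is hyperbolic, \eqref{eq:affine} gives $\max_zf_z(a)/f_z(b)\simeq(s+t+\delta(x,y))/t$. Hence
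\[d_K(a,b)=\log\frac{s+t+\delta(x,y)}{\sqrt{st}}+O(1).\]
The Gromov product of $a,b$ at $0$ is thus $-\frac12\log(s+t+\delta(x,y))+O(1)$. This gives Gromov hyperbolicity and identifies the boundary.

Conversely, let $d_K$ be Gromov hyperbolic. Then $K$ is strictly convex and $C^1$ \cite{KN,Ben1}. Given $x\ne y$, take a small $\varepsilon\le\min\{\delta(x,y),\delta(y,x)\}$. The triangle with vertices $0,(1-\varepsilon)x,(1-\varepsilon)y$ is slim. So a point $m$ of the side opposite $0$ is at bounded distance from points $a=(1-s)x$ and $b=(1-t)y$, and $f_z(a)\simeq f_z(m)\simeq f_z(b)$ for all $z$. Taking $z=x$ gives $t+\delta(x,y)\lesssim s\lesssim\delta(x,y)$. By symmetry, $s\simeq t\simeq\delta(x,y)\simeq\delta(y,x)$. For general $z$ we now get $\delta(z,x)\lesssim\delta(z,y)+\delta(y,x)$.

For (ii), the balls of $\delta$ are cut from $\partial K$ by planes. They and their complements are path connected, which gives LLC. Put $S(x,t)=\{a\in K:f_x(a)\le t\}$. By \eqref{eq:affine}, if $S(x,t)$ meets $S(y,t)$ then $\delta(x,y)\lesssim t$, and if $\delta(x,y)\lesssim t$ then $S(x,t)\subset S(y,Ct)$. The homothety with center $x$ and ratio $\varepsilon<1$ maps $S(x,t)$ into $S(x,\varepsilon t)$. Therefore, if the points $x_i$ are $\varepsilon t$-separated and within distance $t$ of $x$, the sets $S(x_i,c\varepsilon t)$ are disjoint subsets of $S(x,Ct)$. Each occupies a fraction $\gtrsim\varepsilon^3$ of its volume. This proves the doubling property.
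\end{proof}

Part (ii) proves that (ii) implies (i) in Theorem \ref{thm:main}.

\subsection{Conductivities}
From now on $X$ is a doubling LLC $2$-sphere. We replace $d(x,y)$ by the infimal diameter of a continuum containing $x$ and $y$. This is a bi-Lipschitz change after which \textit{all balls are connected}. We normalize $\diam X=1$, so that $X\setminus B(x,r)\neq\emptyset$ for $r\le1/2$.

The \textit{data} are the doubling constant and the LLC constant $\lambda$. Constants $C,c$, and those implicit in $\lesssim$ and $\simeq$, depend only on the data unless a further dependence is shown. Fix an integer $Q\geq1$ such that an $r$-separated subset of a ball of radius $Lr$, $L\ge1$, has $\lesssim L^Q$ points.

A \textit{conformal structure} on $X$ is a homeomorphism onto $\widehat\C$. Gradients, arc length and area then refer to the spherical metric, while balls always refer to $d$. A \textit{conductivity} is a continuous function $\sigma\colon X\to(0,\infty)$. A \textit{cutoff} for $B(x,r)$ is a continuous $W^{1,2}$ function $\psi\colon X\to[0,1]$ equal to $1$ on $B(x,r)$ and to $0$ outside $B(x,2r)$. Define
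\[\capa_\sigma(x,r)=\inf_\psi\int_X\sigma|\nabla\psi|^2.\]
By truncation and mollification, smooth cutoffs give the same infimum. The energy of a maximum of functions is at most the sum of their energies. So a cutoff for a ball can be assembled from functions equal to $1$ on smaller balls that cover it. We refer to this as \textit{covering}.

\begin{lemm}\label{lem:circuit}
Suppose that $\capa_{1/\sigma}(x,r)<M$ and $X\setminus B(x,2\lambda r)\ne\emptyset$. For each Borel function $g\ge0$ there is a smooth Jordan curve $J\subset B(x,2r)\setminus B(x,r)$ that separates $B(x,r)$ from $X\setminus B(x,2\lambda r)$ and satisfies
\[\Big(\int_Jg\,ds\Big)^2\le M\int_{B(x,2r)}\sigma g^2.\]
\end{lemm}
\begin{proof}
Take a smooth cutoff with $\int\sigma^{-1}|\nabla\psi|^2<M$. By the coarea formula and the Cauchy--Schwarz inequality, some regular level set $\{\psi=t\}$, $0<t<1$, satisfies the estimate. One of its components separates $x$ from a given point outside $B(x,2\lambda r)$. The connectedness of $B(x,r)$ and LLC give the stated separation.
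\end{proof}

\subsection{Polyhedral approximation}
We use the following result of Bonk and Kleiner \cite[Section 6]{BK}.

\begin{thm}\label{thm:tri}
For $0<s\le1$ and each maximal $s$-separated set in $X$, there is a triangulation of $X$ whose vertices include this set, whose edges have diameter at most $Cs$, whose valence is at most $C$, and which has at most $C$ vertices in each ball of radius $s$.
\end{thm}

\begin{lemm}\label{lem:base}
For each sufficiently small $r_0$ there is a conformal structure on $X$ with $\capa_1(x,r_0)\lesssim1$ for all $x$.
\end{lemm}
\begin{proof}
The boundary of a face in Theorem \ref{thm:tri} lies in a ball $B(v,Cs)$. By LLC, $X\setminus B(v,\lambda Cs)$ lies on one side of it. For small $s$ that side contains vertices, so the face is the other side. Hence, for a suitable $s\simeq r_0$, all faces have diameter less than $r_0/2$. Make each face a unit equilateral triangle and uniformize the resulting Riemann surface. The piecewise linear function equal to $1$ at the vertices in $B(x,3r_0/2)$ and to $0$ at the others is a cutoff for $B(x,r_0)$. It is nonconstant on boundedly many faces.
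\end{proof}

\section{Building balanced conductivities}\label{sec:cond}

This section proves the following substitute for an upper bound on area.

\begin{thm}\label{thm:bal}
For each $\varepsilon\in(0,1)$ there are a conformal structure on $X$, a conductivity $\sigma$, and a function $\kappa\colon X\times[\varepsilon,1]\to(0,\infty)$ such that
\begin{gather}
\capa_\sigma(x,r)\lesssim\kappa(x,r),\qquad\capa_{1/\sigma}(x,r)\lesssim\kappa(x,r)^{-1},\label{eq:bal}\\
\kappa(y,s)\le C(L)\kappa(x,r)\quad\text{if }d(x,y)\le Lr\text{ and }L^{-1}\le s/r\le L.\label{eq:slow}
\end{gather}
The constants do not depend on $\varepsilon$.
\end{thm}

Call $\sigma$ \textit{$(M,r)$-normal} if $\capa_\sigma(x,r)<M$ and $\capa_{1/\sigma}(x,r)<M$ for all $x$. The theorem follows by iterating the next statement, in which it is essential that $M_0$ does not depend on $M$.

\begin{prop}\label{prop:step}
There is $M_0$, depending only on the data, such that for each $M\ge1$ there is $L_*=L_*(M)\ge2$ with the following property. If $\sigma$ is $(M,r)$-normal and $L_*r\le1/2$, then $w\sigma$ is $(M_0,L_*r)$-normal for some function $w>0$. Moreover, $|\log w|\le C(M)$ and $\log w$ is $C(M)/r$-Lipschitz.
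\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:bal}]
Apply Lemma \ref{lem:base} with $r_0\le\varepsilon/2$. Fix $M\ge M_0$, depending only on the data, such that $\sigma_0=1$ is $(M,r_0)$-normal. Let $r_k=L_*^kr_0$, and let $m$ be the last index with $r_m\le1/2$. Proposition \ref{prop:step} gives $(M,r_k)$-normal conductivities $\sigma_k=w_0\cdots w_{k-1}$ for $k\le m$. Put $\sigma=\sigma_m$.

For $r\in[\varepsilon,1]$ let $k\le m$ be the last index with $2r_k\le r$, and put $\kappa(x,r)=w_k(x)\cdots w_{m-1}(x)$. Then $r\simeq r_k$. Summing a geometric series shows that $\log\kappa(\cdot,r)$ is $C/r$-Lipschitz. Since $|\log w_j|\le C$, this gives \eqref{eq:slow}. It also gives $\sigma\simeq\kappa(x,r)\sigma_k$ on $B(x,2r)$, so \eqref{eq:bal} follows by covering with balls of radius $r_k$.
\end{proof}

\subsection{Networks}
In the rest of this section we rescale $d$ so that $r=1$. Let $V$ be a maximal $1$-separated set. Join distinct $v,v'\in V$ by an edge if $d(v,v')<4$, and let $\rho$ be the graph distance. Then $d\le4\rho$ on $V$, so a $\rho$-ball of radius $n\ge1$ has $\lesssim n^Q$ vertices. Since balls are connected, any two vertices in $B(x,R)$ are joined by a path in $V\cap B(x,R+1)$.

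For an integer $s\ge1$, an \textit{$s$-network} is a finite family of connected subsets of $V$, called \textit{islands}, and of $\rho$-geodesics of length $s$, called \textit{wires}, with two properties. Each wire begins and ends in two different islands, called its \textit{ends}. Any two members have $\rho$-distance at least $s$, unless they are a wire and one of its ends. If a wire $\beta$ runs from $P$ to $P'$, it follows that
\begin{equation}\label{eq:ends}
\rho(\beta(t),P)=t,\qquad\rho(\beta(t),P')=s-t.
\end{equation}

\begin{lemm}\label{lem:net}
There is $N\geq100$, depending only on the data, with the following property. Let $\ell\ge1$ be an integer, $\Lambda=N\ell$, and $Z$ a maximal $\Lambda$-separated subset of $(V,d)$. There is an $\ell$-network such that:
\begin{enumerate}
\item each island has diameter at most $12\Lambda$, and each ball of radius $\Lambda$ meets $\lesssim1$ members;
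\item each $z\in Z$ lies in an island, and if $z'\in Z\cap B(z,5\Lambda)$, then the islands of $z$ and $z'$ are joined by a chain of wires and islands inside $B(z,30\Lambda)$.
\end{enumerate}
\end{lemm}
\begin{proof}
We perform $N_0$ rounds, each turning a $100t$-network into a $t$-network, where $N_0$ will depend only on the data. Put $N=100^{N_0+1}$. We begin with the $(\Lambda/100)$-network that has the points of $Z$ as islands and no wires.

In each round every wire $\beta$ is \textit{shortened}. We retain one of the segments $\beta[30t,31t]$ and $\beta[70t,71t]$, and add the two remaining pieces, with their endpoints, to the respective ends. By \eqref{eq:ends} this yields a $t$-network. Moreover:
\begin{itemize}
\item[$(*)$] If a vertex $y$ of the network has $\rho$-distance at least $2t$ from all retained segments, then it lies in an enlarged island and has $\rho$-distance at least $2t$ from the other enlarged islands.
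\end{itemize}
Indeed, let $y'$ be a vertex of the network with $\rho(y,y')<2t$. Then $y,y'$ lie in one old member, or in an old wire and one of its ends. No retained segment lies between them, so they belong to the same enlarged island. Over all rounds, shortening keeps an island within $d$-distance $\Lambda/20$ of its original position.

Each island will be assigned to a point $z\in Z$ and will remain in $B(z,6\Lambda)$. The initial islands are assigned to themselves. Fix a pair $z,z'$ as in (ii) and a path $\gamma$ from $z$ to $z'$ in $V\cap B(z,5\Lambda+1)$. The \textit{local graph} of the pair has as vertices the islands assigned to points of $B(z,20\Lambda)$, and as edges the wires between them. It includes every member within $\rho$-distance $100t$ of $\gamma$.

Suppose that $z$ and $z'$ lie in different components of this graph. We show how to merge two components during one round. Let $A$ be the union of the members in the component of $z$, and $A'$ the union of those in the other components. Then $\rho(A,A')\ge100t$. Let $\gamma(j)$ be the first vertex with $\rho(\gamma(j),A')=t$, and $\gamma(i)$ the last earlier vertex with $\rho(\gamma(i),A)=t$. The set $\gamma[i,j]$ has $\rho$-distance at least $t$ from the whole network. Make it a new island, assigned to $z$. As new wires, take geodesics of length $t$ from $\gamma(i)$ to some $y\in A$ and from $\gamma(j)$ to some $y'\in A'$.

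An old wire within $\rho$-distance $2t$ of $y$ belongs to $A$ and is therefore far from $y'$, and conversely. So we can choose all retained segments at $\rho$-distance at least $2t$ from $y$ and $y'$. By $(*)$, each new wire is at $\rho$-distance at least $t$ from all members other than its ends. We have obtained a $t$-network whose local graph has one component fewer.

Divide the pairs into boundedly many classes so that, within a class, the points $z$ are $100\Lambda$-separated. The operations for pairs in one class do not interact and can be done simultaneously. Treat the classes in turn. If at most $m$ islands are assigned to each point when a class is started, each local graph has at most $Cm$ vertices. Thus $Cm$ rounds connect all pairs in that class, after which at most $(C+1)m$ islands are assigned to each point. This bounds the total number of rounds by some $N_0$; any unused rounds only shorten. Connections are never lost, and each new island comes with two wires. Both assertions follow.
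\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}
Implicit constants in this proof do not depend on $M$. Choose an integer $b\ge M$, large in terms of $M$ and the data, and put
\[n=b^{Q+4},\quad\ell=b^{Q+6},\quad\Lambda=N\ell,\quad\Theta=e^b,\quad R=100\Lambda,\quad L_*=32\lambda^2R.\]
In particular we require $\Theta\ge M\Lambda^Q$. Fix the network of Lemma \ref{lem:net}. Choose a Borel map $\pi\colon X\to V$ with $d(x,\pi x)<1$, and write $\rho(x,\cdot)$ for $\rho(\pi x,\cdot)$.

\step{Step 1: Interpolation.}
For $v\in V$ take a cutoff $\psi_v$ for $B(v,1)$ with $\int\sigma|\nabla\psi_v|^2<M$. For $F\colon V\to\R$ put $\widehat F=\sum F(v)\psi_v/\sum\psi_v$. Then $\widehat F(x)$ is an average of values of $F$ at $\pi x$ and its neighbors. Let $|\nabla F|(v)$ be the maximum of $|F(v')-F(v)|$ over neighbors $v'$ of $v$. Since $\sum\psi_v\ge1$, we have $|\nabla\widehat F|\le\sum|\nabla F|(v)|\nabla\psi_v|$. Thus, for Borel $g\ge0$,
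\begin{equation}\label{eq:interp}
\int g\sigma|\nabla\widehat F|^2\lesssim M\sum_v|\nabla F|(v)^2\sup_{B(v,2)}g.
\end{equation}

\step{Step 2: The weight.}
For a wire $\beta$ put $e_\beta=e^{-\rho(\cdot,\beta)}$ and define subsets of $X$ by
\[T_\beta=\{\rho(\cdot,\beta)\le3b\},\quad D_\beta^0=\{\rho(\cdot,\beta(0))\le10b\},\quad D_\beta^1=\{\rho(\cdot,\beta(\ell))\le10b\}.\]
The sets $T_\beta$ are disjoint. Let $t_\beta$ be the infimum of $\int_{T_\beta}e_\beta\sigma|\nabla u|^2$ over continuous $W^{1,2}$ functions equal to $0$ on $D_\beta^0$ and to $1$ on $D_\beta^1$. Let $F$ be the truncation of $3\rho(\cdot,\beta(0))/\ell-1$ to $[0,1]$. Testing with $\widehat F$ and using $\sum_ve_\beta(v)\lesssim\ell$, we get
\begin{equation}\label{eq:long}
t_\beta\lesssim M/\ell.
\end{equation}
Put $c_\beta=\min\{1/t_\beta,\Theta\}$, so that $1\le c_\beta\le\Theta$. For islands put $c_P=\Theta$. Define
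\[W(v)=\max_Oc_Oe^{-\rho(v,O)},\]
where $O$ ranges over all members of the network. Then $\log W$ changes by at most $1$ along an edge, and $|\log W|\le b+C\Lambda^Q$. Let $\log w$ be the interpolation of $\log W$ by a $C$-Lipschitz partition of unity subordinate to the balls $B(v,2)$. This $w$ has the required bounds, and $w\simeq W(v)$ on $B(v,8)$.

We claim that
\begin{equation}\label{eq:tube}
w\simeq c_\beta e_\beta\quad\text{on }T_\beta\setminus(D_\beta^0\cup D_\beta^1).
\end{equation}
Let $x$ be in this set and $j=\rho(x,\beta)\le3b$. A nearest vertex of $\beta$ is more than $7b$ from both endpoints. By \eqref{eq:ends}, every other member has $\rho$-distance at least $7b-j\ge b+j$ from $x$. Its contribution to $W(\pi x)$ is at most $e^{-j}\le c_\beta e_\beta(x)$, as claimed.

\step{Step 3: Capacity for $w\sigma$.}
Fix $x_0\in X$ and let $B=B(x_0,3L_*/2)$. Put $a(P)=1$ if the island $P$ meets $B$, and $a(P)=0$ otherwise. Let $F(v)=a(P)$ if $\rho(v,P)\le3b$, and let $F$ be the indicator of $B$ at all other vertices.

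For a wire $\beta$ from $P$ to $P'$, take a competitor $0\le u_\beta\le1$ for $t_\beta$ with energy at most $t_\beta+1/\Theta$. Put $g_\beta=a(P)(1-u_\beta)+a(P')u_\beta$. Let $\chi_\beta$ be the interpolation from Step 1 of the indicator of $\{\rho(\cdot,\beta)\le2b+1\}$. Then
\[\psi=\widehat F+\sum_\beta\chi_\beta(g_\beta-\widehat F)\]
is a cutoff for $B(x_0,L_*)$, since all members have diameter at most $12\Lambda$. We have
\[\nabla\psi=\sum\chi_\beta\nabla g_\beta+\Xi,\qquad\Xi=\Big(1-\sum\chi_\beta\Big)\nabla\widehat F+\sum(g_\beta-\widehat F)\nabla\chi_\beta.\]
By \eqref{eq:tube}, $\int w\sigma|\chi_\beta\nabla g_\beta|^2\lesssim c_\beta(t_\beta+1/\Theta)\le2$, and only boundedly many $g_\beta$ are nonconstant.

The term $\Xi$ vanishes a.e.\ where $\rho(x,\beta)\le2b$ for a wire $\beta$, since $\chi_\beta=1$ there. It also vanishes a.e.\ where $\rho(x,P)\le2b$ for an island $P$. Indeed, $\widehat F(x)=a(P)$ there. If in addition $x\in T_\beta$, then $P$ is an end of $\beta$ and, by \eqref{eq:ends}, $x$ is within $\rho$-distance $8b$ of the corresponding endpoint. So $g_\beta(x)=a(P)$ as well. At all remaining points $w\lesssim\Theta e^{-2b}=1/\Theta$. By \eqref{eq:interp},
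\[\int_{B(x_0,2L_*)}w\sigma|\Xi|^2\lesssim M\Lambda^Q/\Theta\le1.\]
Hence $\capa_{w\sigma}(x_0,L_*)\lesssim1$.

\step{Step 4: Oscillation along the network.}
Let $z,z'\in Z$ with $d(z,z')<5\Lambda$. Let $f$ be a smooth function on $B(z,40\Lambda)$ that satisfies the maximum and minimum principles. We prove that
\begin{equation}\label{eq:osc}
|f(z)-f(z')|^2\lesssim E:=\int_{B(z,40\Lambda)}w\sigma|\nabla f|^2.
\end{equation}
For $v\in V\cap B(z,35\Lambda)$ put $m(v)=\osc_{B(v,4)}f$. By covering, $\capa_{1/\sigma}(v,4)\lesssim M$. Lemma \ref{lem:circuit} with $g=|\nabla f|$ and the two principles give $m(v)^2\lesssim M\int_{B(v,8)}\sigma|\nabla f|^2$. Thus
\begin{equation}\label{eq:sum}
\sum_vW(v)m(v)^2\lesssim ME.
\end{equation}
Consider the chain from Lemma \ref{lem:net}, which has boundedly many members. An island, or a wire with $c_\beta=\Theta$, has $\lesssim\Lambda^Q$ vertices, all with $W=\Theta$. By Cauchy--Schwarz, the squared oscillation of $f$ on it is $\lesssim\Lambda^QME/\Theta\le E$. It remains to compare the values of $f$ at the endpoints of a wire with $c_\beta t_\beta=1$. Write $f_t=f(\beta(t))$.

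Let $S(t)$ be the part of the sum \eqref{eq:sum} over $\rho(v,\beta(t))\le10b$. Since $\beta$ is a geodesic, $\sum_tS(t)\lesssim bME$. Choose integers $t\in[n,2n]$ and $t'\in[\ell-2n,\ell-n]$ with $S(t)+S(t')\lesssim bME/n$. By \eqref{eq:sum} and \eqref{eq:long},
\[|f_0-f_t|^2+|f_{t'}-f_\ell|^2\lesssim nME/c_\beta\lesssim nM^2E/\ell\le E.\]

To estimate $f_t-f_{t'}$, put $\tau=\rho(\cdot,\beta(0))$. Let $\chi,\chi'$ be the interpolations of the indicators of $\{\tau\le t\}$ and $\{\tau\ge t'\}$. The function
\[f^\circ=\chi f_t+\chi'f_{t'}+(1-\chi-\chi')f\]
is defined on all of $X$, equals $f_t$ on $D_\beta^0$, and equals $f_{t'}$ on $D_\beta^1$. Since $c_\beta t_\beta=1$ and $c_\beta e_\beta\lesssim w$,
\begin{align*}
|f_t-f_{t'}|^2&\le c_\beta\int_{T_\beta}e_\beta\sigma|\nabla f^\circ|^2\\
&\lesssim E+c_\beta\int_{T_\beta}e_\beta\sigma\big(|f-f_t|^2|\nabla\chi|^2+|f-f_{t'}|^2|\nabla\chi'|^2\big).
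\end{align*}
Apply \eqref{eq:interp} to the term with $\chi$. Only vertices with $|\tau(v)-t|\le1$ and $j=\rho(v,\beta)\le3b+1$ contribute, and there are $\lesssim b^Q$ of them. From such a vertex, follow a shortest path to $\beta$ and then follow $\beta$ to $\beta(t)$. This path has length at most $2j+1\le10b$, and $W\ge c_\beta e^{-j}$ along it. By Cauchy--Schwarz,
\[c_\beta e^{-j}\sup_{B(v,2)}|f-f_t|^2\lesssim bS(t).\]
So the term with $\chi$ is $\lesssim Mb^{Q+1}S(t)\lesssim M^2b^{Q+2}E/n\le E$. The term with $\chi'$ is treated in the same way. This proves \eqref{eq:osc}.

\step{Step 5: Capacity for $1/(w\sigma)$.}
Take a smooth conductivity $\sigma'\simeq w\sigma$ and fix $x_0\in X$. Lemma \ref{lem:circuit}, with $g=0$ and radii $R,4\lambda R,16\lambda R$, gives nested smooth Jordan curves $J_1,J_2,J_3$ around $x_0$. Let $\Omega$ be the ring between $J_1$ and $J_3$. Solve $\operatorname{div}(\nabla\psi/\sigma')=0$ in $\Omega$ with $\psi=1$ on $J_1$ and $\psi=0$ on $J_3$, and put $I=\int_\Omega|\nabla\psi|^2/\sigma'$. The form $\omega=*d\psi/\sigma'$ is closed. By Green's formula, its periods are the integer multiples of $I$, and its period on $J_2$ is $\pm I$.

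Let $Z'$ be the set of points of $Z$ within distance $2\Lambda$ of $J_2$. It has boundedly many elements. For $z\in Z'$ we have $B(z,40\lambda\Lambda)\subset\Omega$. By LLC, a continuum outside $B(z,40\Lambda)$ joins the two components of $X\setminus\Omega$. So every loop in $B(z,40\Lambda)$ has winding number zero in $\Omega$, and $\omega=df$ on this ball. The primitive solves $\operatorname{div}(\sigma'\nabla f)=0$ and has $\sigma'$-energy at most $I$. For $z'\in Z'\cap B(z,5\Lambda)$ let $\alpha(z,z')$ be the integral of $\omega$ along a path from $z$ to $z'$ in $B(z,10\Lambda)$. Then $\alpha$ is well defined and antisymmetric, and $|\alpha|\lesssim\sqrt I$ by \eqref{eq:osc}.

Cut $J_2$ into arcs of diameter less than $\Lambda$ and join their endpoints to nearby points of $Z'$. This gives a closed walk in $Z'$ along which $\alpha$ sums to $\pm I$. The walk contains a simple cycle with nonzero sum. That sum is a period of $\omega$ and has boundedly many terms. Hence $I\lesssim\sqrt I$, that is, $I\lesssim1$.

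Extended by constants, $\psi$ equals $1$ on $B(x_0,R)$ and vanishes outside $B(x_0,L_*)$. By covering, $\capa_{1/(w\sigma)}(x,L_*)\lesssim1$ for all $x$.\qed

\section{Distortion of harmonic coordinates}\label{sec:dist}

Fix $p\in X$ and put $Y=X\setminus\{p\}$. Choose $o,o'$ with $d(o,p)\ge1/2$ and $d(o,o')=1/4$. In this section we apply Theorem \ref{thm:bal} with a fixed small $\varepsilon$. After a M\"obius transformation, $p=\infty$ and $Y=\C$. Changing $\sigma$ by a factor at most $2$, we make it smooth, and constant near $p$. Multiplying $\sigma$ and $\kappa$ by the same constant, we arrange that $\kappa(o,1)=1$.

\subsection{The convex potential}
Let $\mathcal U$ be the space of solutions of $\operatorname{div}(\sigma\nabla u)=0$ on $\C$ such that $u(o)=0$ and $u(z)=\operatorname{Re}(az)+O(1)$ for some $a\in\C$. Each $a$ determines exactly one solution, by the Lax--Milgram lemma and the maximum principle. So $\dim\mathcal U=2$. Define the conjugate $\tilde u$ by $d\tilde u=\sigma*du$ and $\tilde u(o)=0$.

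We recall a standard argument; compare \cite{AN}. If $u\ne0$, then $u+i\tilde u/\sigma(p)$ is quasiregular, and it is holomorphic near $\infty$ with a simple pole. It has degree one on $\widehat\C$, so it is a homeomorphism by Sto\"ilow factorization \cite{AIM}. At a critical point of $u$ its local degree would be at least two, by the Hartman--Wintner expansion \cite{HW}. Thus $(u,\tilde u)\colon Y\to\R^2$ is a diffeomorphism, with Jacobian $\sigma|\nabla u|^2$.

In particular, $\mathcal U$ has a basis with $(u_1,\tilde u_1)(o')=(1,0)$ and $(u_2,\tilde u_2)(o')=(0,-1)$. Put
\[U=(u_1,u_2),\qquad U^*=(-\tilde u_2,\tilde u_1).\]
Both maps are local diffeomorphisms, because no nonzero element of $\mathcal U$ has a critical point. Both are proper, and hence are diffeomorphisms onto $\R^2$. The form $\langle U^*,dU\rangle$ is closed, since $du_1\wedge*du_2=du_2\wedge*du_1$. Let $\Phi$ be its primitive with $\Phi(o)=0$, and put
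\begin{equation}\label{eq:breg}
\begin{split}
\delta(x,y)&=\Phi(y)-\Phi(x)-\langle U^*(x),U(y)-U(x)\rangle,\\
D(x,y)&=\delta(x,y)+\delta(y,x)=\langle U^*(x)-U^*(y),U(x)-U(y)\rangle.
\end{split}
\end{equation}
The function $\varphi=\Phi\circ U^{-1}$ has gradient $U^*\circ U^{-1}$. If $\mathsf J$ is the Jacobi matrix of $U$, then that of $U^*$ is $\sigma(\det\mathsf J)\mathsf J^{-T}$. So the Hessian of $\varphi$ is the definite matrix $\sigma(\det\mathsf J)\mathsf J^{-T}\mathsf J^{-1}$. Since $D(o,o')=1$, it is positive definite. Thus $\delta\ge0$.

Let $\mathsf M(x,y)$ be the matrix, in the basis $u_1,u_2$, of the linear map
\[u\mapsto\big(u(x)-u(y),\,\tilde u(x)-\tilde u(y)\big).\]
The link between single harmonic functions and the convex potential is the identity
\begin{equation}\label{eq:det}
D(x,y)=|\det\mathsf M(x,y)|.
\end{equation}

\subsection{Distortion estimates}
Given a nonzero $u\in\mathcal U$, a point $z\in X$ and $r\in[\varepsilon,1]$, put
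\[G=G_u=\big(u,\tilde u/\kappa(z,r)\big),\]
and extend it to a homeomorphism $X\to\R^2\cup\{\infty\}$. In this subsection $|\cdot|$ is the maximum norm. We say that $G$ \textit{separates $E$ from $F$ with ratio $T$} if $|G-\xi|\le s$ on $E$ and $|G-\xi|\ge Ts$ on $F$, for some $\xi\in\R^2$ and $s>0$. Put $A=(2\lambda)^5$ and $\varepsilon'=3\lambda A\varepsilon$.

\begin{lemm}\label{lem:five}
Suppose that each of two continua $E,F$ meets both $B(z,r)$ and $X\setminus B(z,Ar)$. If $G$ separates $E$ from $F$ with ratio $T$, then $T\lesssim1$.
\end{lemm}
\begin{proof}
Assume $T>1$. Write $\kappa=\kappa(z,r)$ and $(G-\xi)/s=(v_1,v_2)$. Put $m=\max\{|v_1|,|v_2|\}$. Let $g_i=|\nabla v_i|/m$ on $\{1<m<T\}$ and $g_i=0$ elsewhere. The Jacobian of $(v_1,v_2)$ equals both $\kappa^{-1}\sigma|\nabla v_1|^2$ and $\kappa\sigma^{-1}|\nabla v_2|^2$. A change of variables gives
\[\int\sigma g_1^2=8\kappa\log T,\qquad\int\sigma^{-1}g_2^2=8\kappa^{-1}\log T.\]
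Apply Lemma \ref{lem:circuit} at $z$ with the radii $(2\lambda)^{i-1}r$, $1\le i\le5$. Use $\sigma$ and $g_1$ for odd $i$, and $1/\sigma$ and $g_2$ for even $i$. We obtain nested Jordan curves $J_1,\dots,J_5$, each meeting $E$ and $F$. By \eqref{eq:bal} and \eqref{eq:slow},
\[\sum_{i\text{ odd}}\int_{J_i}g_1\,ds+\sum_{i\text{ even}}\int_{J_i}g_2\,ds\lesssim\sqrt{\log T}.\]

For $1<t<T$ the Jordan curve $\{m=t\}$ consists of two vertical sides, where $|v_1|=t$, and two horizontal sides, where $|v_2|=t$. Call $t$ bad if a vertical side meets an odd curve or a horizontal side meets an even curve. The measure of the bad set with respect to $dt/t$ is at most the sum above. If $T$ is large, some $t$ is therefore not bad.

Each of $J_1,J_3,J_5$ meets $\{m=t\}$, necessarily in a horizontal side. So one horizontal side meets two of them. Being connected, it also meets an even curve lying between them. This is a contradiction.
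\end{proof}

\begin{prop}\label{prop:dist}
Let $r\in[\varepsilon',1]$, $L\ge1$, and $x,y,y'\in Y$. Suppose that $d(x,y')\ge r$, that $d(y,p)\ge r$, and that $B(z,Lr)$ meets both $\{x,y'\}$ and $\{y,p\}$. Then, for all $u\in\mathcal U$,
\[|G_u(x)-G_u(y)|\le C(L)|G_u(x)-G_u(y')|.\]
\end{prop}
\begin{proof}
Let $u\neq0$, $\xi=G(x)$ and $s=|G(y')-\xi|$. Suppose that $|G(y)-\xi|\ge T^{k+1}s$, where $T$ and $k$ will be chosen in terms of $L$. Let $E$ be the preimage of the segment from $\xi$ to $G(y')$. Let $F$ be the preimage of the ray from $G(y)$ to $\infty$ pointing away from $\xi$, with $p$ included. Both continua have diameter at least $r$ and meet $B(z,Lr)$.

The Jordan curves $S_j=\{|G-\xi|=T^js\}$, $1\le j\le k$, separate $E$ from $F$. So they meet the connected set $B(z,Lr)$. None lies in a ball of radius $r/(3\lambda)$, since LLC would then allow us to join $E$ to $F$ outside that ball. Put $r'=r/(3\lambda A)\ge\varepsilon$, and choose $k$ so that fewer than $k$ balls of radius $r'$ cover $B(z,Lr)$. Two of the curves $S_j$ meet the same ball $B(z',r')$, and both leave $B(z',Ar')$. By \eqref{eq:slow}, the map $(u,\tilde u/\kappa(z',r'))$ separates one from the other with ratio $T/C(L)$. For large $T$ this contradicts Lemma \ref{lem:five}.
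\end{proof}

\begin{cor}\label{cor:est}
The following estimates hold.
\begin{enumerate}
\item If $d_p(x,y)\le t\,d_p(x,y')$ and $d(x,y'),d(y,p)\ge\varepsilon'$, then $D(x,y)\le C(t)D(x,y')$.
\item Let $\varepsilon'\le r\le1/4$. Then $|U|,|U^*|\le C(r)$ outside $B(p,r)$. If $x,y\in Y$ and $d(x,y)\ge r$, then $|U(x)-U(y)|$, $|U^*(x)-U^*(y)|$ and $D(x,y)$ are at least $c(r)>0$.
\item If $r\ge\varepsilon'$ and $d(x,p)\ge3r$, then $\osc_{B(x,r)}u\le(1-c)\osc_{B(x,2r)}u$ for all $u\in\mathcal U$, and likewise for $\tilde u$.
\end{enumerate}
\end{cor}
\begin{proof}
In (i), put $r=\min\{d(x,y'),d(y,p)\}$. Lemma \ref{lem:cross} gives $\min\{d(x,y),d(y',p)\}\le C(t)r$. So Proposition \ref{prop:dist} applies with $z=x$ or $z=p$. It compares two linear maps on $\mathcal U$ at every vector, and hence compares their determinants. The factor $\kappa(z,r)$ cancels, and \eqref{eq:det} gives (i).

For (ii), apply the proposition with $z=o$ and $L=2/r$. By \eqref{eq:slow}, $\kappa(o,r)$ is comparable to $1$ with a constant depending on $r$. Thus, for $a\in\R^2$,
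\[\sup_{y''\notin B(p,r)}|\mathsf M(x,y'')a|\le C(r)|\mathsf M(x,y)a|\qquad\text{if }d(x,y)\ge r.\]
Recall that $|\mathsf M(o,o')a|=|a|$. Taking $(x,y)=(o,o')$ gives the upper bounds. Taking $y''=o$ and $y''=o'$ gives $|a|\le C(r)|\mathsf M(x,y)a|$. This bounds the rows and the determinant of $\mathsf M(x,y)$ from below.

For (iii), let $B=B(x,2r)$ and $z=x$, and give $\mathcal U$ the norm $\|u\|=\diam G_u(\overline B)$. If $y\in B(x,r)$ and $y'\in\partial B$, the proposition gives $\|u\|\lesssim|G_u(y)-G_u(y')|$ for all $u$. So some $u$ with $\|u\|\lesssim1$ has $G_u(y)-G_u(y')=(1,0)$. Regard $U$ as the evaluation map into the dual of $\mathcal U$. We have shown that $\|U(y)-U(y')\|\ge c$ in the dual norm. As $U$ is a homeomorphism onto the plane, $U(B)$ contains the $c$-neighborhood of $U(B(x,r))$. Therefore, for every $u$,
\[\osc_Bu\ge\osc_{B(x,r)}u+c\|u\|\ge\osc_{B(x,r)}u+c\osc_Bu.\]
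For $\tilde u$, use the vector $(0,1)$ and the homeomorphism $U^*$.
\end{proof}

\section{Uniformization of spheres}\label{sec:unif}

\subsection{The limiting convex function}
Let $\varepsilon\to0$ with $p,o,o'$ fixed. By Corollary \ref{cor:est}(ii), the maps $U,U^*$ are locally uniformly bounded on $Y$. By iteration of (iii), they are asymptotically equicontinuous on compact sets. The same holds for $\Phi$, because $0\le\delta\le D$. So a subsequence converges locally uniformly to continuous maps.

From now on $U,U^*,\Phi$ denote the limits, and $\delta,D$ are given by \eqref{eq:breg}. We have $\delta\ge0$ and $D(o,o')=1$. Corollary \ref{cor:est}(ii) holds for all $r\in(0,1/4]$, and
\begin{equation}\label{eq:weak}
d_p(x,y)\le t\,d_p(x,y')\quad\Longrightarrow\quad D(x,y)\le C(t)D(x,y').
\end{equation}
Since $d_p$ is a quasimetric, so is $D$. The maps $U,U^*$ are injective, and hence open embeddings. As $0\le\delta\le D$, the function $\varphi=\Phi\circ U^{-1}$ is $C^1$ on $U(Y)$ with gradient $U^*\circ U^{-1}$.

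Note that $\Phi(y)=\delta(o,y)$. Putting $\Phi^*(x)=\delta(x,o)$, we have
\begin{equation}\label{eq:young}
\delta(x,y)=\Phi^*(x)+\Phi(y)-\langle U^*(x),U(y)\rangle\ge0.
\end{equation}
Thus the pairs $(U,\Phi)$ and $(U^*,\Phi^*)$ play symmetric roles. By Corollary \ref{cor:est}(ii), the images of $B(o,1/4)$ under $U$ and $U^*$ contain a disk of radius $c$ about $0$, and $\Phi,\Phi^*\lesssim1$ on this ball. So \eqref{eq:young} gives
\begin{equation}\label{eq:lin}
|U|\lesssim1+\Phi,\qquad|U^*|\lesssim1+\Phi^*.
\end{equation}

\begin{lemm}\label{lem:limit}
The maps $U,U^*$ are homeomorphisms onto $\R^2$, and $\delta\simeq D$. As $y\to p$, we have $\Phi(y),\Phi^*(y)\to\infty$, $U(y)/\Phi(y)\to0$ and $U^*(y)/\Phi^*(y)\to0$.
\end{lemm}
\begin{proof}
We first show that $D(o,y)\to\infty$ as $y\to p$. Otherwise, by \eqref{eq:lin}, there are $y_k\to p$ along which $U$ and $U^*$ converge. Then $D(y_k,y_l)\to0$ as $k,l\to\infty$. But for large $k$ and much larger $l$, \eqref{eq:weak} gives $1=D(o,o')\lesssim D(o,y_k)\lesssim D(y_k,y_l)$, a contradiction.

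Next suppose that $x\neq y$ and that the segment $\xi_t=(1-t)U(x)+tU(y)$ lies in $U(Y)$. The function
\[g(t)=\langle\nabla\varphi(\xi_t)-\nabla\varphi(\xi_0),\xi_1-\xi_0\rangle/D(x,y)\]
increases from $0$ to $1$. The quasimetric inequality for $x,U^{-1}(\xi_t),y$ reads
\[1\le C_0\max\{tg(t),(1-t)(1-g(t))\}.\]
So $g(t)\ge1/C_0$ for $t>1-1/C_0$, and
\begin{equation}\label{eq:sym}
\delta(x,y)=D(x,y)\int_0^1g\,dt\ge C_0^{-2}D(x,y).
\end{equation}

If $U(Y)\ne\R^2$, there is $\xi\notin U(Y)$ with $t\xi=U(y_t)$ for $0\le t<1$. Then $y_t\to p$ as $t\to1$. By \eqref{eq:sym}, the function $k(t)=\varphi(t\xi)$ satisfies $tk'(t)=D(o,y_t)\le C_0^2k(t)$. So $k$, and with it $D(o,y_t)$, stays bounded as $t\to1$. This contradicts the first paragraph. Hence $U$ is onto and \eqref{eq:sym} holds for all pairs. By symmetry $U^*$ is onto.

It follows that $\Phi\simeq\Phi^*\to\infty$ at $p$. For $R>0$, let $U^*(x)$ range over the circle of radius $R$ in \eqref{eq:young}. This shows that $R|U|-\Phi$ is bounded above, so $U/\Phi\to0$. The last assertion is symmetric.
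\end{proof}

In particular, $\varphi$ is a strictly convex $C^1$ function on $\R^2$ with superlinear growth.

\subsection{Proof of Theorem \ref{thm:main}}
It remains to prove that (i) implies (ii).

\step{Step 1: The convex body.}
The projective map $(\xi,s)\mapsto(\xi,s)/(1+s)$ takes the epigraph of $\varphi$ to a convex set. Let $K$ be its closure. By \eqref{eq:lin}, $\diam K\lesssim1$. Since $\varphi\lesssim1$ on a disk of radius $c$, the body $K$ contains a ball of radius $\gtrsim1$. By Lemma \ref{lem:limit}, the closure adds only the point $(0,0,1)$, and
\[h(y)=\frac{(U(y),\Phi(y))}{1+\Phi(y)},\qquad h(p)=(0,0,1)\]
defines a homeomorphism $h\colon X\to\partial K$. For $(\zeta,t)\in\R^2\times\R$ put
\[a_x(\zeta,t)=\frac{t+(1-t)\Phi^*(x)-\langle U^*(x),\zeta\rangle}{1+\Phi^*(x)},\qquad a_p(\zeta,t)=1-t.\]
These affine functions depend continuously on $x\in X$, again by Lemma \ref{lem:limit}. The kernel $\Delta(x,y)=a_x(h(y))$ is therefore continuous. For $x,y\in Y$,
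\begin{equation}\label{eq:kernel}
\begin{gathered}
\Delta(x,y)=\frac{\delta(x,y)}{(1+\Phi^*(x))(1+\Phi(y))},\\
\Delta(x,p)=\frac1{1+\Phi^*(x)},\qquad\Delta(p,y)=\frac1{1+\Phi(y)}.
\end{gathered}
\end{equation}
Thus $\Delta$ vanishes exactly on the diagonal, and $\Delta(x,y)\simeq\Delta(y,x)$.

The plane $\{a_x=0\}$ supports $K$ and touches it only at $h(x)$, so $K$ is strictly convex. The supporting plane at $h(x)$ is unique for $x\in Y$, since $\varphi$ is $C^1$. A supporting function at $h(p)$ has the form $\alpha(1-t)+\langle v,\zeta\rangle$, where $\alpha+\langle v,\xi\rangle\ge0$ for all $\xi\in\R^2$. This forces $v=0$. Hence $\partial K$ is $C^1$.

By \eqref{eq:lin}, $|\nabla a_x|\lesssim1$. Since $\Delta(x,o)+\Delta(x,p)=1$ and $\diam K\lesssim1$, also $|\nabla a_x|\gtrsim1$. Consequently
\[\delta_K(h(x),h(y))\simeq\Delta(x,y)\lesssim1.\]

\step{Step 2: Cross-ratios.}
We claim that, for $x\ne z$ and $y\ne q$ in $X$,
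\begin{equation}\label{eq:cr}
\frac{d(x,y)d(z,q)}{d(x,z)d(y,q)}\le t\quad\Longrightarrow\quad\frac{\Delta(x,y)\Delta(z,q)}{\Delta(x,z)\Delta(y,q)}\le C(t).
\end{equation}
By continuity we may take four distinct points of $Y$. The cross-ratios of $d$ and $d_p$ agree, and those of $\Delta$ and $D$ are comparable by \eqref{eq:kernel}. By Lemma \ref{lem:cross} and symmetry, we may assume that $d_p(x,y)\le C(t)\min\{d_p(x,z),d_p(y,q)\}$. Then \eqref{eq:weak} gives $D(x,y)\le C(t)\min\{D(x,z),D(y,q)\}$. The quasimetric inequality along $z,x,y,q$ now gives $D(z,q)\le C(t)\max\{D(x,z),D(y,q)\}$. Multiplying the two estimates proves \eqref{eq:cr}.

\step{Step 3: Quasisymmetry.}
For each $z\in X$, at least two of the points $q\in\{o,o',p\}$ satisfy $\Delta(z,q)\gtrsim1$. Indeed, for $z\in Y$ these three values are comparable to $D(z,o)$, $D(z,o')$ and $D(o,o')$, each divided by the largest of the three. The two largest sides of a quasimetric triangle are comparable. The case $z=p$ follows by continuity.

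Suppose that $d(x,y)\le2d(x,z)$ and $x\neq z$. At least two of $o,o',p$ have distance at least $1/8$ from $y$. So we can choose $q$ among them with $d(y,q)\ge1/8$ and $\Delta(z,q)\gtrsim1$. Then \eqref{eq:cr} with $t=16$ gives
\[\Delta(x,y)\lesssim\Delta(x,z).\]
Together with the triangle inequality for $d$, this shows that $\Delta$ is a quasimetric. So $K$ is hyperbolic, and $(\partial K,\delta_K)$ is doubling by Proposition \ref{prop:body}. The same estimate and \cite[Theorem 10.19]{Hei} show that $h$ is quasisymmetric. All constants depend only on the data.\qed

\subsection{Proofs of the applications}
Corollary \ref{cor:hilbert} follows from Theorem \ref{thm:main} and Proposition \ref{prop:body}.

\begin{proof}[Proof of Theorem \ref{thm:plane}]
We have $D_\varphi(U(x),U(y))=D(x,y)$. The quasisymmetric map $h$ is quasi-M\"obius \cite{Vai}. That is, \eqref{eq:cr} holds with a bound $C(t)$ that tends to $0$ with $t$. For $q=p$ the first cross-ratio is $d_p(x,y)/d_p(x,z)$, and the second is comparable to $D(x,y)/D(x,z)$. So $U$ is quasisymmetric.
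\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:circles}]
Take the curves $h^{-1}(\Pi\cap\partial K)$, where $\Pi$ is a plane meeting the interior of $K$. By strict convexity, three distinct boundary points lie on exactly one such plane. Let $x,y\in\Pi\cap\partial K$. The set of $z\in\Pi\cap\partial K$ with $\delta_K(x,z)\le\delta_K(x,y)$ is the intersection of a closed convex curve with a half-plane. It is therefore a continuum containing $x$ and $y$. Since $h^{-1}$ is quasisymmetric, our curves have uniformly bounded turning. They are also doubling, so the theorem of Tukia and V\"ais\"al\"a \cite{TV} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BK}]
Use the triangulation in Lemma \ref{lem:base}, and let $r\ge2r_0$. By Ahlfors regularity, $\lesssim(r/r_0)^2$ faces meet $B(x,2r)$. Take a $2/r$-Lipschitz function equal to $1$ on $B(x,5r/4)$ and to $0$ outside $B(x,7r/4)$, and interpolate its vertex values linearly. This is a cutoff of bounded energy. So Theorem \ref{thm:bal} holds with $\sigma=\kappa=1$. In Section \ref{sec:dist} we then have $u_2=\tilde u_1$ and $U=U^*$. In the limit, $\varphi(\xi)=|\xi|^2/2$. Thus $K$ is an ellipsoid and $\delta_K(x,y)\simeq|x-y|^2$.
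\end{proof}

\section{Example: Rickman's rug}\label{sec:ex}

For $0<\alpha<1$, equip $\R^2$ with the metric $d(x,y)=|x_1-y_1|+|x_2-y_2|^\alpha$. This plane is not quasisymmetric to the Euclidean plane. We exhibit a convex model of the kind in Theorem \ref{thm:plane}.

Choose $s,t>0$ with $s+t=1/2$ and $st=4^{-2/\alpha}$. Let $\mu$ and $\nu$ be the self-similar probability measures on $[0,1]$ that divide the mass of each $4$-adic interval among its quarters in the proportions $(s,t,t,s)$ and $(t,s,s,t)$, respectively. Extend them to $\R$ by self-similarity and reflection. In each case the first and last weights agree, so both measures are doubling. The identity $\mu(I)\nu(I)=|I|^{2/\alpha}$ holds for $4$-adic intervals, and therefore up to a constant for all intervals.

Let $F_\mu,F_\nu$ be the distribution functions vanishing at $0$, and put
\[U(x)=(F_\mu(x_1),x_2),\qquad\varphi(\xi)=\int_0^{\xi_1}F_\nu(F_\mu^{-1}(\tau))\,d\tau+\frac{\xi_2^2}{2}.\]
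Then $\varphi$ is strictly convex and $C^1$, and
\[D_\varphi(U(x),U(y))\simeq|x_1-y_1|^{2/\alpha}+|x_2-y_2|^2\simeq d(x,y)^{2/\alpha}.\]
The anisotropy that prevents conformal uniformization is absorbed by the two mutually singular measures, one governing position and the other governing slope.

\end{document}
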